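\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\B{\mathbb{B}}
\newcommand\Cscr{\mathscr{C}}
\newcommand\Escr{\mathscr{E}}
\newcommand\Iscr{\mathscr{I}}
\newcommand\Oscr{\mathscr{O}}
\newcommand\Sscr{\mathscr{S}}
\newcommand\Uscr{\mathscr{U}}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\newcommand\dist{\operatorname{dist}}

\begin{document}

\title[Embeddings that are not limits of Fatou--Bieberbach maps]
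{Holomorphic embeddings of the ball that are not limits of Fatou--Bieberbach maps}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\B$ be the unit ball of $\C^2$. By the Anders\'en--Lempert theorem, an injective holomorphic map $\B\to\C^2$ is a limit of automorphisms of $\C^2$ if and only if its image is Runge. Injective entire maps need not have Runge images, which raises the question whether they approximate every injective holomorphic map of the ball. We show that they do not. The counterexample can be chosen polynomial, and it also serves for the bidisc. Moreover, for every $r>1$, the limits of maps which are injective on $r\B$ form a nowhere dense subset of the space of injective holomorphic maps $\B\to\C^2$. It follows that a generic normalised univalent map of $\B$ does not embed in a Loewner chain. We also find a holomorphically embedded closed ball in $\C^2$ whose complement is not an Oka manifold. The obstruction is a hull defined by entire curves, which we estimate by the length--area method.
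\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $D$ be a convex domain in $\C^n$, $n>1$, and let $\phi:D\to\C^n$ be an injective holomorphic map. Anders\'en and Lempert \cite{AL} proved that $\phi$ is a locally uniform limit of automorphisms of $\C^n$ precisely when $\phi(D)$ is a Runge domain; see also \cite{FR} and the survey \cite{FK}. Examples of Wermer \cite{Wermer} show that the Runge condition can fail. The next class of global maps to consider consists of all injective holomorphic maps $\C^n\to\C^n$. We call them \emph{Fatou--Bieberbach maps}, automorphisms included. Answering a question of Rosay and Rudin \cite{RR}, Wold \cite{Wold} found such a map with non-Runge image. His method was developed by Boc Thaler and Forstneri\v c \cite{BF}, and recently by Huang, Kutzschebauch and Rong \cite{HKR}. The Runge obstruction thus disappears for this larger class, and the following question remains.

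\smallskip
\emph{Is every injective holomorphic map from a convex domain in $\C^n$ to $\C^n$ a locally uniform limit of Fatou--Bieberbach maps?}
\smallskip

In this paper we show that the answer is negative, both for the ball and for the bidisc in $\C^2$. We write $\Delta_r=\{\zeta\in\C:|\zeta|<r\}$ and $\Delta=\Delta_1$. The open unit ball of $\C^2$ is denoted by $\B$, and $P=\Delta_{1/\sqrt2}\times\Delta_{1/\sqrt2}\subset\B$ is the inscribed bidisc. The following is a consequence of Theorem \ref{th:robust}.

\begin{theorem}\label{th:main}
There is a polynomial map $\phi:\C^2\to\C^2$, injective on a neighbourhood of $\overline\B$, such that no sequence of Fatou--Bieberbach maps converges to $\phi$ locally uniformly on $P$. In particular, no such sequence converges to $\phi$ on $\B$.
\end{theorem}

This behaviour is typical, and approximation already fails for maps which are injective on a slightly larger ball. Let $\Iscr$ be the space of injective holomorphic maps $\B\to\C^2$ with the compact-open topology. For $r>1$, let $\Iscr_r$ be the closure in $\Iscr$ of the set of restrictions of injective holomorphic maps $r\B\to\C^2$.

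\begin{theorem}\label{th:generic}
For every $r>1$, the set $\Iscr_r$ is nowhere dense in $\Iscr$.
\end{theorem}

By Hurwitz's theorem, $\Iscr$ is locally closed in the Fr\'echet space $\Oscr(\B,\C^2)$, so it is a Baire space. Hence a generic map in $\Iscr$ belongs to none of the sets $\Iscr_r$.

We give two applications. Every normalised univalent function on the disc is the initial element of a Loewner chain. The corresponding problem on the ball of $\C^n$ was studied by Arosio, Bracci and Wold \cite{ABW15}, and Forn\ae ss and Wold \cite{FW} gave a counterexample for $n=3$. We settle the case $n=2$ in a stronger form: the maps which embed in a Loewner chain are nowhere dense; see Corollary \ref{cor:Loewner}.

The second application concerns Kusakabe's theorem \cite{Kusakabe} that $\C^n\setminus K$ is an Oka manifold for every compact polynomially convex set $K\subset\C^n$, $n>1$. One may ask whether the same holds when $K$ is a compact strongly pseudoconvex domain; see the discussion of Oka domains in \cite{F23}. By Corollary \ref{cor:Oka}, this fails in $\C^2$ even if $K$ is biholomorphic to the closed ball.

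A related phenomenon appears in the work of Forstneri\v c and Sigur{\dh}ard\'ottir \cite{FS} on families of Stein structures. They identify uncontrolled growth of hulls as the obstruction to approximation in families. They produce such growth by comparing a ball with the hull of its image under a non-Runge embedding. Our obstruction can be expressed as a similar comparison with a different hull. The polynomial hull is of no use for our problem, since it is a Fatou--Bieberbach map that makes it grow in \cite[Sect.\ 4]{FS}. In Section \ref{sec:hull} we introduce a hull, defined by entire curves, which remains under control along Fatou--Bieberbach maps and their limits.

The main task is to find an embedded ball for which this hull is too large. In Section \ref{sec:trap} we arrange six pieces of real hypersurfaces so that a complex curve passing between them must have at least twice as many sheets as it has, up to a boundary term. The method of Ahlfors \cite{Ahlfors} then excludes entire curves. In Section \ref{sec:wild} we place these pieces in the image of a map of the type used by Wermer. The argument is specific to dimension two, and we make no claim for $n\ge3$.

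\section{Hulls with respect to entire curves}\label{sec:hull}

In this section we give a necessary condition for a map to be a limit of Fatou--Bieberbach maps. By an \emph{entire curve} we mean a nonconstant holomorphic map from $\C$.

\begin{definition}\label{def:hull}
The \emph{entire hull} $\Escr(K)$ of a compact set $K\subset\C^2$ is the set of points of $\C^2$ which do not lie on any entire curve in $\C^2\setminus K$.
\end{definition}

Clearly $K\subset\Escr(K)$, and $\Escr(K)$ increases with $K$. If $K$ is convex then $\Escr(K)=K$, because every point outside $K$ lies on a complex line missing $K$.

We shall use the following standard consequence of Rouch\'e's theorem for holomorphic maps.

\begin{lemma}\label{lem:Rouche}
Let $U\subset\C^2$ be open, $\phi:U\to\C^2$ be injective and holomorphic, and $L\subset\phi(U)$ be compact. Then $L\subset\Phi(U)$ for all $\Phi$ in a neighbourhood of $\phi$ in $\Oscr(U,\C^2)$.
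\end{lemma}

\begin{proposition}\label{prop:necessary}
If $\phi\in\Iscr$ is a limit of Fatou--Bieberbach maps, then for every compact convex set $K\subset\B$ we have
\begin{equation}\label{eq:tame}
	\Escr(\phi(K))\cap\phi(\B)=\phi(K).
\end{equation}
\end{proposition}

\begin{proof}
Let $p\in\B\setminus K$. Choose disjoint open sets $U,U'\subset\B$ such that $U$ is convex, $K\subset U$ and $p\in U'$. By Lemma \ref{lem:Rouche} there is a Fatou--Bieberbach map $\Phi$ with $\phi(K)\subset\Phi(U)$ and $\phi(p)=\Phi(p')$ for some $p'\in U'$. Take a complex line through $p'$ which misses $U$. Since $\Phi$ is injective, its restriction to this line is an entire curve through $\phi(p)$ which misses $\phi(K)$.
\end{proof}

The analogue of \eqref{eq:tame} for polynomial hulls is false. For Wold's map $\Phi$ and a suitable ball $K$, the polynomial hull of $\Phi(K)$ meets $\Phi(\C^2)$ in a noncompact set; see \cite[Lemma 4.2]{FS}.

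\section{A trap for entire curves}\label{sec:trap}

In this section we describe compact sets whose entire hulls contain an explicit open set. We use coordinates $(x,y)$ on $\C^2$ and write $\C^*=\C\setminus\{0\}$. For $c\in\C^*$, the conic $\{xy=c\}$ is a cylinder, and we think of $\log|x|$ as the height on it.

\begin{definition}\label{def:trap}
Let $V_0,V_1,V_2\Subset\C^*$ be connected open sets with Lipschitz boundaries, and let $u_j^-<u_j^+$ be continuous real functions on $\overline V_j$. Denote by $I_j(c)$ the open interval $(u_j^-(c),u_j^+(c))$. Assume that there are open discs $D_a,D_b\subset V_0\cap V_1\cap V_2$ with the following properties.
\begin{enumerate}[\rm (a)]
\item For $c\in D_a$, the intervals $I_1(c)$ and $I_2(c)$ are disjoint and contained in $I_0(c)$.
\item For $c\in D_b$, we have $I_0(c)\subset I_1(c)\cap I_2(c)$.
\end{enumerate}
Set
\begin{align*}
	T_j&=\{(x,y): xy\in V_j,\ \log|x|\in I_j(xy)\},\\
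	W_j^\pm&=\{(x,y): xy\in\overline V_j,\ \log|x|=u_j^\pm(xy)\}.
\end{align*}
Let $T$ be the union of the three open sets $T_j$, and $W$ the union of the six compact sets $W_j^\pm$. We call $(W,T)$ a \emph{trap} with \emph{walls} $W_j^\pm$.
\end{definition}

Suppose that a complex curve missing the walls has $m_j$ sheets in $T_j$ over $V_j$. Condition (a) gives $m_1+m_2\le m_0$, while (b) gives $m_0\le m_1$ and $m_0\le m_2$. If the numbers $m_j$ are finite, they must therefore vanish. This is the familiar doubling argument against holonomy invariant measures in foliation theory; cf.\ Plante \cite{Plante}. An entire curve may have infinitely many sheets, so we need a version with an error term. Let $\sigma$ denote Lebesgue measure on $\C$.

\begin{theorem}\label{th:trap}
For every trap $(W,T)$ there is a constant $C>0$ with the following property. If $R>1$, $g=(g_1,g_2):\Delta_R\to\C^2\setminus W$ is holomorphic and $f=g_1g_2$, then
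\begin{equation}\label{eq:trap}
	\int_{\Delta\cap g^{-1}(T)}|f'|^2\,d\sigma\le\frac{C}{\log R}.
\end{equation}
\end{theorem}

We recall the Poincar\'e inequality for functions of bounded variation \cite[Theorem 3.44]{AFP}. Let $V\subset\C$ be a bounded connected open set with Lipschitz boundary. Suppose that $\nu\in L^1(V)$ and $\Lambda\ge0$ satisfy $|\int_V\nu\,d\beta|\le\Lambda\sup|\beta|$ for every smooth real $1$-form $\beta$ with compact support in $V$. If $m$ is the mean value of $\nu$ on $V$, then
\begin{equation}\label{eq:Poincare}
	\int_V|\nu-m|\,d\sigma\le C_V\Lambda,
\end{equation}
where $C_V$ depends only on $V$.

\begin{proof}[Proof of Theorem \ref{th:trap}]
We may assume that $f$ is nonconstant. Put $U_j=g^{-1}(T_j)$. For $0<r<R$ define
\[
	A_j(r)=\int_{U_j\cap\Delta_r}|f'|^2\,d\sigma,\qquad
	L_j(r)=\int_{U_j\cap b\Delta_r}|f'(\tau)|\,|d\tau|,
\]
and let $A=A_0+A_1+A_2$ and $L=L_0+L_1+L_2$. The constants $C_1,C_2,C_3$ below depend only on the trap.

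Fix $r$. For $c\in V_j$, let $\nu_j(c)$ be the number of solutions of $f=c$ in $U_j\cap\Delta_r$, counted with multiplicity. By the change of variables formula, the mean value of $\nu_j$ on $V_j$ is $m_j=A_j(r)/\sigma(V_j)$.

Let $\beta$ be a smooth real $1$-form with compact support $S\subset V_j$. Since $g$ misses the walls, $U_j\cap f^{-1}(S)$ is the preimage under $g$ of the compact set
\[
	\{(x,y):xy\in S,\ u_j^-(xy)\le\log|x|\le u_j^+(xy)\}.
\]
It is therefore closed in $\Delta_R$. Hence the form which equals $f^*\beta$ on $U_j$ and zero elsewhere is smooth on $\Delta_R$. Applying Stokes' theorem to it on $\Delta_r$ gives
\[
	\Big|\int_{V_j}\nu_j\,d\beta\Big|
	=\Big|\int_{U_j\cap\Delta_r}f^*d\beta\Big|
	=\Big|\int_{U_j\cap b\Delta_r}f^*\beta\Big|
	\le L_j(r)\sup|\beta|.
\]
From \eqref{eq:Poincare} we obtain the following form of the first covering theorem of Ahlfors \cite{Ahlfors}:
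\begin{equation}\label{eq:covering}
	\int_{V_j}|\nu_j-m_j|\,d\sigma\le C_1L(r),\qquad j=0,1,2.
\end{equation}

By condition (a) we have $\nu_1+\nu_2\le\nu_0$ on $D_a$. By condition (b) we have $\nu_0\le\nu_1$ and $\nu_0\le\nu_2$ on $D_b$. Averaging these inequalities over the respective discs and using \eqref{eq:covering}, we get
\begin{align*}
	m_1+m_2&\le m_0+C_2L(r),\\
	m_0&\le m_1+C_2L(r),\\
	m_0&\le m_2+C_2L(r).
\end{align*}
Adding the first inequality to each of the other two shows that $m_1,m_2\le 2C_2L(r)$. Then $m_0\le3C_2L(r)$, and hence
\begin{equation}\label{eq:isoperimetric}
	A(r)\le C_3L(r),\qquad 0<r<R.
\end{equation}

The function $A$ is nondecreasing and locally absolutely continuous. For almost every $r$ we have $A_j'(r)=\int_{U_j\cap b\Delta_r}|f'|^2|d\tau|$, so the Cauchy--Schwarz inequality gives
\[
	L(r)^2\le3\sum_{j=0}^2L_j(r)^2\le6\pi rA'(r).
\]
If $A(1)>0$, we combine this with \eqref{eq:isoperimetric} and integrate:
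\[
	\log R=\int_1^R\frac{dr}{r}\le6\pi C_3^2\int_1^R\frac{A'(r)}{A(r)^2}\,dr\le\frac{6\pi C_3^2}{A(1)}.
\]
Thus $A(1)\le6\pi C_3^2/\log R$ in all cases. The left hand side of \eqref{eq:trap} is at most $A(1)$, so the proof is complete.
\end{proof}

\begin{corollary}\label{cor:trap}
If $(W,T)$ is a trap then $T\subset\Escr(W)$.
\end{corollary}

\begin{proof}
Let $g:\C\to\C^2\setminus W$ be holomorphic with $g(0)\in T_j$. Letting $R\to\infty$ in \eqref{eq:trap} shows that $f'$ vanishes near $0$. Hence $g_1g_2$ equals a constant $c\in V_j$. The continuous function $\log|g_1|$ omits both endpoints of $I_j(c)$, and its value at $0$ lies in $I_j(c)$. It is therefore bounded. By Liouville's theorem $g_1$ is constant, and so is $g_2=c/g_1$.
\end{proof}

\section{A wild embedding of the ball}\label{sec:wild}

We now construct an embedded ball which contains the walls of a trap $(W,T)$ but does not contain $T$. The coordinates on the source are denoted by $(z,w)$.

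\begin{theorem}\label{th:wild}
There exist an injective holomorphic map $\phi$ from a neighbourhood of $\overline\B$ to $\C^2$, a trap $(W,T)$, and a number $0<t<1/\sqrt2$ satisfying the following conditions.
\begin{enumerate}[\rm (i)]
\item $W\subset\phi(\Delta_t\times\Delta_t)$.
\item $\phi(t,w_0)\in T$ for some $w_0\in\Delta_t$.
\item $T\not\subset\phi(\overline\B)$.
\end{enumerate}
\end{theorem}

Like Wermer's map of the bidisc, $\phi$ will take conics to conics. It induces a locally injective map $Q$ of their parameter discs, and it sends different sheets of $Q$ to different heights. We first prepare these data.

Let $\gamma_0,\gamma_1,\gamma_2:[0,1]\to\C^*$ be smooth embedded arcs from a point $a$ to a point $b\ne a$ which meet only at their endpoints. For instance, take the segment $[2,4]$ and the two semicircles having it as a diameter. Let $\lambda_j^\pm$ be the affine functions on $[0,1]$ with the following values at the endpoints:
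\begin{equation}\label{eq:table}
\begin{array}{c|rr|rr|rr}
 &\lambda_0^-&\lambda_0^+&\lambda_1^-&\lambda_1^+&\lambda_2^-&\lambda_2^+\\ \hline
 s=0&-5&5&-4&-1&1&4\\
 s=1&-1&1&-2&2&-3&3
\end{array}
\end{equation}
The first row is ordered as in condition (a) of Definition \ref{def:trap}, and the second as in condition (b). The entries in each row are distinct integers, and $\lambda_j^+-\lambda_j^-\ge2$ on $[0,1]$.

\begin{lemma}\label{lem:Qh}
There are holomorphic functions $Q$ and $h$ on a neighbourhood of $\overline\Delta$ with the following properties.
\begin{enumerate}[\rm (A)]
\item $Q'$ has no zeros, and the only zero of $Q$ is the origin.
\item The map $(Q,\re h):\overline\Delta\to\C\times\R$ is injective.
\item For each $j\in\{0,1,2\}$ and each sign there is a holomorphic function $q_j^\pm$ on a neighbourhood of $\gamma_j([0,1])$, with values in $\Delta\setminus\{0\}$, such that $Q(q_j^\pm(c))=c$ and
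\[
	\big|\re h\big(q_j^\pm(\gamma_j(s))\big)-\lambda_j^\pm(s)\big|<1/4,\qquad s\in[0,1].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The six arcs $\Gamma_j^\pm=\{(\gamma_j(s),\lambda_j^\pm(s)):s\in[0,1]\}$ in $\C^*\times\R$ are pairwise disjoint. Choose a smooth immersed path $\gamma:[0,1]\to\C$ with $\gamma^{-1}(0)=\{0\}$ which runs through each $\gamma_j$ twice, on six disjoint closed subintervals of $(0,1)$. Choose a smooth real function $\lambda$ on $[0,1]$ such that $(\gamma,\lambda)$ parametrises the six arcs $\Gamma_j^\pm$ on these subintervals.

The immersion $(\gamma,\lambda):[0,1]\to\C\times\R$ is injective on the union of the six subintervals and $\{0\}$, and hence on a neighbourhood of this set. The target has dimension three. By general position, a $\Cscr^1$-small perturbation which is fixed near this set makes $(\gamma,\lambda)$ an embedding. The properties of $\gamma$ stated above are preserved.

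Extend $\gamma$ smoothly past the endpoints. The map $Q(s,s')=\gamma(s)+is'\gamma'(s)$ is a local diffeomorphism on a thin open rectangle $\Sigma$ containing $E=[0,1]\times\{0\}$. Give $\Sigma$ the complex structure for which $Q$ is holomorphic. By the uniformisation theorem we may identify $\Sigma$ with a domain in $\C$. Then $E$ is a smooth arc in $\C$, and we regard $\lambda$ as a function on $E$.

Since $Q$ is locally injective, the set of pairs of distinct points of $E$ with the same image under $Q$ is compact. On such pairs, the two values of $\lambda$ differ by at least a fixed positive number. Mergelyan's theorem therefore gives a polynomial $h$ such that $|h-\lambda|<1/4$ on $E$ and $(Q,\re h)$ is injective on $E$. This map is also locally injective, so it is injective on a neighbourhood $\Sigma'\subset\Sigma$ of $E$. After shrinking $\Sigma'$, the initial point of $E$ is the only zero of $Q$ in $\Sigma'$.

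Choose a Jordan domain with real analytic boundary which contains $E$ and is relatively compact in $\Sigma'$. Identify it with $\Delta$ by a Riemann map taking the initial point of $E$ to $0$. The Riemann map extends biholomorphically across the boundary, so (A) and (B) hold.

Finally, each $\Gamma_j^\pm$ corresponds to a subarc of $E\setminus\{0\}$ which $Q$ maps bijectively onto $\gamma_j([0,1])$. Thus $Q$ is biholomorphic on a neighbourhood of this subarc in $\Delta\setminus\{0\}$. Its inverse $q_j^\pm$ satisfies (C).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:wild}]
Let $Q$, $h$ and $q_j^\pm$ be as in Lemma \ref{lem:Qh}, and put $h_j^\pm=\re h\circ q_j^\pm$. Let $V_j$ be the open $\delta$-neighbourhood of $\gamma_j([0,1])$, and let $D_a,D_b$ be the discs of radius $\delta$ centred at $a,b$. We take $\delta>0$ so small that $V_j\Subset\C^*$ has Lipschitz boundary, $q_j^\pm$ is defined near $\overline V_j$, and
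\begin{equation}\label{eq:heights}
\begin{gathered}
	h_j^+-h_j^->1\ \text{ on }\overline V_j,\\
	|h_j^\pm-\lambda_j^\pm(0)|<1/4\ \text{ on }D_a,\qquad
	|h_j^\pm-\lambda_j^\pm(1)|<1/4\ \text{ on }D_b.
\end{gathered}
\end{equation}

By (A), the set
\[
	\Pi=\{(q,q')\in\overline\Delta\times\overline\Delta: q\ne q',\ Q(q)=Q(q')\}
\]
is compact, and $q,q'\ne0$ on it. In view of (B) and (C), there is a number $0<\kappa<1$ such that $\kappa\le|q_j^\pm|\le1-\kappa$ on $\overline V_j$ and
\begin{equation}\label{eq:kappa}
	|q|\ge\kappa,\quad|q'|\ge\kappa,\quad|\re h(q)-\re h(q')|\ge\kappa
	\qquad\text{for }(q,q')\in\Pi.
\end{equation}
Set $\mu=\log(2/\kappa)$ and fix $N>4\mu/\kappa$. Define
\begin{equation}\label{eq:phi}
	\phi(z,w)=\Big(z\,e^{Nh(q)},\ 2w\,\frac{Q(q)}{q}\,e^{-Nh(q)}\Big),\qquad q=2zw.
\end{equation}
The function $Q(q)/q$ is holomorphic and has no zeros near $\overline\Delta$. Hence $\phi$ is holomorphic near the set $\{|2zw|\le1\}$, which contains $\overline\B$. The product of the two components of $\phi$ equals $Q(q)$.

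\smallskip
\emph{Injectivity.} A map of the form $(zF(q),wG(q))$ with $q=2zw$ has Jacobian determinant $\frac{d}{dq}\big(qF(q)G(q)\big)$. For $\phi$ this equals $2Q'(q)\ne0$. It thus suffices to prove that $\phi$ is injective on $\overline\B$.

Suppose that $\phi(z,w)=\phi(z',w')$ for two points of $\overline\B$, and let $q=2zw$ and $q'=2z'w'$. Then $Q(q)=Q(q')$. If $q=q'$, the two points agree by \eqref{eq:phi}. Otherwise $(q,q')\in\Pi$, so $|z|,|z'|\in[\kappa/2,1]$ by \eqref{eq:kappa}. Comparing the moduli of the first components gives
\[
	N\kappa\le N|\re h(q)-\re h(q')|=\big|\log|z|-\log|z'|\big|\le\mu.
\]
This contradicts the choice of $N$.

\smallskip
\emph{The trap.} On $\overline V_j$ define
\[
	u_j^\pm=Nh_j^\pm+\tfrac12\log\big(|q_j^\pm|/2\big).
\]
The second summand lies in $[-\mu/2,0]$, and $\mu/2<N/8$. By \eqref{eq:heights} we have
\begin{equation}\label{eq:width}
	u_j^+-u_j^->N-\mu/2>\mu\quad\text{on }\overline V_j.
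\end{equation}
On $D_a$ and on $D_b$, each function $u_j^\pm/N$ differs by less than $3/8$ from the corresponding entry of \eqref{eq:table}. The six functions are therefore ordered like the first row on $D_a$ and like the second row on $D_b$. Hence they define a trap $(W,T)$.

\smallskip
\emph{Conditions} (i)--(iii). Choose $t$ with $\sqrt{(1-\kappa)/2}<t<1/\sqrt2$. Given $(x,y)\in W_j^\pm$, put
\[
	q=q_j^\pm(xy),\qquad z=xe^{-Nh(q)},\qquad w=q/(2z).
\]
The equation $\log|x|=u_j^\pm(xy)$ means that $|z|^2=|q|/2$. Thus $|z|=|w|<t$. The first component of $\phi(z,w)$ is $x$, and the product of its components is $Q(q)=xy$. Hence $\phi(z,w)=(x,y)$, which proves (i).

Let $q_*=q_0^-(a)$ and consider the annulus
\[
	Y=\big\{(z,w):2zw=q_*,\ \sqrt{|q_*|/2}<|z|\le1\big\}.
\]
If $(z,w)\in Y$ and $(x,y)=\phi(z,w)$, then $xy=a$ and
\[
	\log|x|-u_0^-(a)=\log|z|-\tfrac12\log(|q_*|/2)\in(0,\mu/2].
\]
By \eqref{eq:width} we have $\phi(Y)\subset T_0$. Since $|q_*|<2t^2$, the point $(t,w_0)$ with $w_0=q_*/(2t)$ lies in $Y$, and $|w_0|<t$. This proves (ii).

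The connected set $Y$ contains the point $(t,w_0)\in\B$ and the point $(1,q_*/2)\notin\overline\B$, so it meets $b\B$. Hence the open set $T$ contains a boundary point of $\phi(\overline\B)$. This proves (iii).
\end{proof}

By (i), there is a closed bidisc $K\subset\Delta_t\times\Delta_t$ with $W\subset\phi(K)$. By (ii) and Corollary \ref{cor:trap}, the point $\phi(t,w_0)\in\phi(\B\setminus K)$ belongs to $\Escr(\phi(K))$. Thus $\phi$ violates \eqref{eq:tame}, and it is not a limit of Fatou--Bieberbach maps on $\B$. A more precise statement is proved in the next section. We also obtain the following.

\begin{corollary}\label{cor:Oka}
There is a compact strongly pseudoconvex domain $K\subset\C^2$ with real analytic boundary, biholomorphic to $\overline\B$, such that some nonempty open subset of $\C^2\setminus K$ meets no entire curve in $\C^2\setminus K$. In particular, $\C^2\setminus K$ is not an Oka manifold.
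\end{corollary}

\begin{proof}
Take $K=\phi(\overline\B)$, which contains $W$. The open set $T\setminus K$ is nonempty by (iii), and it has the stated property by Corollary \ref{cor:trap}. In an Oka manifold of positive dimension every point lies on an entire curve; see \cite[Chap.\ 5]{F17}.
\end{proof}

\section{Failure of approximation by injective maps}\label{sec:main}

In this section we prove Theorems \ref{th:main} and \ref{th:generic}. Both follow from the next result, which says that maps close to $\phi$ do not extend injectively over one fixed disc.

\begin{theorem}\label{th:robust}
Let $\phi$ and $t$ be as in Theorem \ref{th:wild}. There are a number $R>1$ and an open neighbourhood $\Uscr$ of $\phi|_P$ in $\Oscr(P,\C^2)$ such that no map in $\Uscr$ extends to an injective holomorphic map on an open set containing $P\cup(\{t\}\times\overline\Delta_R)$.
\end{theorem}

\begin{proof}
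Write $p(x,y)=xy$. By Theorem \ref{th:wild} (ii) there is an $\eta>0$ such that the map $\ell(\tau)=(t,w_0+\eta\tau)$ satisfies $\ell(\overline\Delta)\subset P$ and $\phi(\ell(\overline\Delta))\subset T$. The function $p\circ\phi\circ\ell(\tau)=Q(2t(w_0+\eta\tau))$ is nonconstant, so
\[
	\epsilon:=\frac12\int_\Delta|(p\circ\phi\circ\ell)'|^2\,d\sigma>0.
\]
By Theorem \ref{th:wild} (i), Lemma \ref{lem:Rouche} and the Cauchy estimates, $\phi|_P$ has an open neighbourhood $\Uscr$ such that every $\Phi\in\Uscr$ satisfies
\[
	W\subset\Phi(\Delta_t\times\Delta_t),\qquad
	\Phi(\ell(\overline\Delta))\subset T,\qquad
	\int_\Delta|(p\circ\Phi\circ\ell)'|^2\,d\sigma>\epsilon.
\]
Let $C$ be the constant from Theorem \ref{th:trap}. Choose $R'>1$ with $C/\log R'<\epsilon$, and set $R=1+\eta R'$.

Suppose that some $\Phi\in\Uscr$ has an injective holomorphic extension as in the statement. Then $g=\Phi\circ\ell$ is holomorphic on $\Delta_{R'}$. The line $\{z=t\}$ misses $\Delta_t\times\Delta_t$, so $g$ misses $W$ by injectivity. Since $g(\Delta)\subset T$, the estimate \eqref{eq:trap} gives $\epsilon<C/\log R'$, a contradiction.
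\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The Taylor polynomials of the map \eqref{eq:phi} converge to it uniformly on a neighbourhood of $\overline\B$. Those of sufficiently high degree are injective near $\overline\B$, and their restrictions to $P$ belong to $\Uscr$. By Theorem \ref{th:robust}, the open set $\Uscr$ contains no restriction of a Fatou--Bieberbach map.
\end{proof}

To prove Theorem \ref{th:generic}, we attach a copy of $\phi$ to a given embedding near a boundary point of $\B$. The use of conformal maps onto dumbbell domains for this purpose comes from the technique of exposing points \cite{FoW,DFW}. Put $e=(3,0)$ and
\[
	S=\overline\B\cup\big([1,2]\times\{0\}\big)\cup(\overline\B+e).
\]

\begin{lemma}\label{lem:join}
Let $F_0$ be an injective holomorphic map from a neighbourhood of $\overline\B\cup(\overline\B+e)$ to $\C^2$. Then $F_0$ is a uniform limit on these two balls of polynomial maps, each of which is injective on a neighbourhood of $S$.
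\end{lemma}

\begin{proof}
Choose $1<\rho<3/2$ such that $F_0$ is defined and injective near $B=\rho\overline\B\cup(\rho\overline\B+e)$. Write
\[
	F_0(z,w)=\alpha(z)+w\beta(z)+w^2G(z,w).
\]
Here $\alpha$ and $\beta$ are holomorphic near $\overline\Delta_\rho\cup(\overline\Delta_\rho+3)$, and $G$ is holomorphic near $B$.

The set $F_0(B)$ consists of two disjoint smoothly embedded closed balls, so its complement is connected. We can thus extend $\alpha$ from the two closed discs to a smooth embedding of $[1,2]$ which maps $(\rho,3-\rho)$ to $\C^2\setminus F_0(B)$. The complement of a complex line in $\C^2$ is connected as well. Hence $\beta$ extends continuously to $[1,2]$ so that $\alpha'(z)$ and $\beta(z)$ are $\C$-linearly independent for all $z\in[1,2]$. Setting $F_0(z,0)=\alpha(z)$ for $z\in[1,2]$ gives a continuous injective map on $B\cup S$.

The compact set $Z=\overline\Delta_\rho\cup[1,2]\cup(\overline\Delta_\rho+3)$ has connected complement in $\C$. Mergelyan's theorem, applied to $\alpha'$ and $\beta$, gives polynomial maps $\alpha_k,\beta_k$ with $\alpha_k(0)=\alpha(0)$ such that $\alpha_k'\to\alpha'$ and $\beta_k\to\beta$ uniformly on $Z$. By integration, $\alpha_k\to\alpha$ uniformly on $Z$. A union of two disjoint closed balls is polynomially convex, so there are polynomial maps $G_k$ converging to $G$ uniformly on $B$. Put
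\[
	F_k(z,w)=\alpha_k(z)+w\beta_k(z)+w^2G_k(z,w).
\]
Then $F_k\to F_0$ uniformly on $B\cup S$. The convergence is locally $\Cscr^1$ in the interior of $B$. At a point $(z,0)$ with $z\in[1,2]$, the differential of $F_k$ has columns $\alpha_k'(z)$ and $\beta_k(z)$. Hence, for large $k$, the differential of $F_k$ is invertible at every point of $S$.

Suppose that for infinitely many $k$ the map $F_k$ identifies two distinct points of $S$. Along a subsequence both points converge, and their limits agree because $F_0$ is injective. The common limit either lies in the interior of $B$, or has a neighbourhood in $S$ contained in the segment. In both cases we get a contradiction with $\Cscr^1$ convergence to an immersion. Thus, for large $k$, the map $F_k$ is injective on $S$ and locally biholomorphic along $S$. It is therefore injective near $S$.
\end{proof}

For $0<s<1$ consider the projective transformation
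\[
	M_s(z,w)=\Big(\frac{z+s}{1+sz},\ \frac{\sqrt{1-s^2}\,w}{1+sz}\Big).
\]
It is injective and holomorphic on $\{z\ne-1/s\}$, and it restricts to an automorphism of $\B$. As $s\to1$, the maps $M_s$ converge to the constant $(1,0)$ locally uniformly on $\{z\ne-1\}$.

\begin{lemma}\label{lem:dumbbell}
There are maps $\Psi_k\in\Iscr$ and numbers $s_k\in(0,1)$, $s_k\to1$, satisfying the following conditions.
\begin{enumerate}[\rm (a)]
\item $\Psi_k\to\mathrm{Id}$ and $\Psi_k\circ M_{s_k}\to\mathrm{Id}+e$ locally uniformly on $\B$.
\item Every neighbourhood of $S$ contains $\Psi_k(\B)$ for all sufficiently large $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k\ge2$ consider the simply connected domain
\[
	\Omega_k=\Delta\cup(\Delta+3)\cup\{\zeta\in\C:0<\re\zeta<3,\ |\im\zeta|<1/k\}.
\]
Let $\psi_k:\Delta\to\Omega_k$ be the Riemann map with $\psi_k(0)=0$ and $\psi_k'(0)>0$. By symmetry, $\psi_k$ is real and increasing on $(-1,1)$. Put $s_k=\psi_k^{-1}(3)\in(0,1)$ and
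\[
	\chi_k(z)=\psi_k\Big(\frac{z+s_k}{1+s_kz}\Big).
\]
This is the Riemann map onto $\Omega_k$ with $\chi_k(0)=3$ and $\chi_k'(0)>0$. By the Carath\'eodory kernel theorem \cite[Chap.\ 1]{Pommerenke}, we have $\psi_k(z)\to z$ and $\chi_k(z)\to z+3$ locally uniformly on $\Delta$. In particular, $s_k\to1$.

Let $\Psi_k$ be the Roper--Suffridge extension \cite{RS} of $\psi_k$, that is,
\[
	\Psi_k(z,w)=\big(\psi_k(z),\ w\sqrt{\psi_k'(z)}\big).
\]
Square roots are chosen positive on $(-1,1)$. This map is injective on $\B$. The chain rule gives
\[
	\Psi_k\circ M_{s_k}(z,w)=\big(\chi_k(z),\ w\sqrt{\chi_k'(z)}\big),
\]
and (a) follows.

To prove (b), take points $(x_k,y_k)=\Psi_k(z_k,w_k)$ with $(z_k,w_k)\in\B$. By Koebe's one-quarter theorem,
\begin{equation}\label{eq:Koebe}
	|y_k|^2<(1-|z_k|^2)|\psi_k'(z_k)|\le4\dist(x_k,b\Omega_k).
\end{equation}
The sequence $(x_k,y_k)$ is thus bounded. We must show that the limit $(x,y)$ of any convergent subsequence lies in $S$.

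If $x\in\Delta$ then $z_k\to x$ along this subsequence, and the first inequality in \eqref{eq:Koebe} gives $|y|^2\le1-|x|^2$. If $x\in\Delta+3$, the same argument with $\chi_k$ in place of $\psi_k$ gives $(x,y)\in\overline\B+e$. In the remaining case $x\in b\Delta\cup[1,2]\cup(b\Delta+3)$, and $\dist(x_k,b\Omega_k)\to0$ along the subsequence. Then $y=0$ by \eqref{eq:Koebe}, so again $(x,y)\in S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:generic}]
Fix $r>1$. Since $\Iscr_r$ is closed, it suffices to show that every nonempty open set $\mathscr V\subset\Iscr$ contains a map outside $\Iscr_r$. Composing a map in $\mathscr V$ with a contraction of $\B$ close to the identity, we find $f\in\mathscr V$ which is injective and holomorphic near $\overline\B$.

Let $\phi$, $t$, $R$ and $\Uscr$ be as in Theorem \ref{th:robust}. Choose $v\in\C^2$ such that $\phi(\overline\B)+v$ is disjoint from $f(\overline\B)$. Apply Lemma \ref{lem:join} to the map which equals $f$ near $\overline\B$ and $\phi(\,\cdot-e)+v$ near $\overline\B+e$. We get a polynomial map $F$, injective on a neighbourhood of $S$, such that
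\[
	F|_\B\in\mathscr V\qquad\text{and}\qquad\big(F(\,\cdot+e)-v\big)\big|_P\in\Uscr.
\]
By Lemma \ref{lem:dumbbell}, for sufficiently large $k$ the map $f_k=F\circ\Psi_k$ is injective on $\B$, belongs to $\mathscr V$, and satisfies $(f_k\circ M_{s_k}-v)|_P\in\Uscr$. We fix such a $k$, so large that also
\[
	M_{s_k}(\{t\}\times\overline\Delta_R)\subset r\B.
\]
This is possible since $(1,0)\in r\B$.

Suppose that $f_k\in\Iscr_r$. As $\Uscr$ is open, there is an injective holomorphic map $\Phi:r\B\to\C^2$ with $(\Phi\circ M_{s_k}-v)|_P\in\Uscr$. The map $\Phi\circ M_{s_k}-v$ is injective and holomorphic on the open set $M_{s_k}^{-1}(r\B)$, which contains $P\cup(\{t\}\times\overline\Delta_R)$. This contradicts Theorem \ref{th:robust}.
\end{proof}

\section{Univalent maps and Loewner chains}\label{sec:Loewner}

Let $\Sscr$ be the class of maps $f\in\Iscr$ with $f(0)=0$ and $df_0=\mathrm{Id}$. A \emph{normalised Loewner chain} is a family $\{f_s\}_{s\ge0}$ in $\Iscr$ such that $e^{-s}f_s\in\Sscr$ for all $s$, and $f_s(\B)\subset f_{s'}(\B)$ whenever $s\le s'$. Denote by $\Sscr^1\subset\Sscr$ the set of initial maps $f_0$ of such chains.

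We use two known facts about the range $\Omega=\bigcup_{s\ge0}f_s(\B)$ of a normalised Loewner chain. First, $\Omega$ is biholomorphic to $\C^2$; see \cite{DGHK} and \cite{ABW15}. Second, $f_0(\B)$ is Runge in $\Omega$. This follows from a theorem of Docquier and Grauert \cite{DG}; see \cite{ABW13,ABW15}.

\begin{corollary}\label{cor:Loewner}
The class $\Sscr^1$ is nowhere dense in $\Sscr$. In particular, there is a polynomial map in $\Sscr$, injective near $\overline\B$, which is not a limit of maps in $\Sscr^1$.
\end{corollary}

\begin{proof}
Let $f_0\in\Sscr^1$, and let $\Theta:\C^2\to\Omega$ be a biholomorphism onto the range of a chain starting at $f_0$. The map $\Theta^{-1}\circ f_0$ has Runge image in $\C^2$. By the Anders\'en--Lempert theorem \cite{AL}, it is a limit of automorphisms $\theta_k$ of $\C^2$. Hence $f_0$ is the limit of the Fatou--Bieberbach maps $\Theta\circ\theta_k$. This shows that $\Sscr^1\subset\Iscr_2$.

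The normalisation $f\mapsto(df_0)^{-1}(f-f(0))$ is a continuous retraction of $\Iscr$ onto $\Sscr$, and it preserves the complement of $\Iscr_2$. By Theorem \ref{th:generic}, the relatively open set $\Sscr\setminus\Iscr_2$ is dense in $\Sscr$. This proves the first assertion. The second follows because polynomial maps which are injective near $\overline\B$ are dense in $\Sscr$, as one sees by dilating and truncating the Taylor series.
\end{proof}

\section{Open problems}\label{sec:problems}

The passage from \eqref{eq:isoperimetric} to \eqref{eq:trap} uses the length--area inequality in one variable. In dimension $n\ge3$, lines would have to be replaced by hyperplanes, and we have no substitute for this step for maps from $\C^{n-1}$.

\begin{problem}
Let $n\ge3$. Is every injective holomorphic map from the unit ball of $\C^n$ to $\C^n$ a limit of Fatou--Bieberbach maps?
\end{problem}

In dimension two it remains to describe the limits of Fatou--Bieberbach maps, as the Anders\'en--Lempert theorem does for automorphisms.

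\begin{problem}
Suppose that $\phi\in\Iscr$ satisfies \eqref{eq:tame} for every compact convex set $K\subset\B$. Is $\phi$ a limit of Fatou--Bieberbach maps?
\end{problem}

The Fatou--Bieberbach maps constructed in \cite{BF} take polynomially convex sets to rationally convex sets. We do not know whether a stronger restriction than \eqref{eq:tame} lies behind this.

\begin{problem}
Does every Fatou--Bieberbach map $\C^2\to\C^2$ take closed balls to rationally convex sets?
\end{problem}

\end{document}
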